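\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[left=30mm,right=30mm,bottom=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\renewcommand{\H}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\J}{\mathcal J}
\newcommand{\1}{\mathbf 1}
\renewcommand{\d}{\mathrm d}
\newcommand{\loc}{\mathrm{loc}}

\title[Long-time behaviour of SNLW on $\R^2$]{Sharp growth and symmetry breaking for the two-dimensional stochastic nonlinear wave equation}
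\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic nonlinear wave equation; Wick ordering; long-time behaviour; relative entropy; symmetry breaking}
\subjclass[2020]{35L71, 60H15, 35B40}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the renormalised cubic wave equation on $\R^2$, forced by space-time white noise and started from rest. The solution grows like $\sqrt{t\log t}$. After rescaling, it converges in law to a constant field equal to $\pm 3/\sqrt{8\pi}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the behaviour as $t\to\infty$ of the solution to
\begin{equation}\label{SNLW}\tag{SNLW}
\begin{cases}
u_{tt}-\Delta u+\wick{u^3}=\xi &\text{on }\R_+\times\R^2,\\
u(0,\cdot)=u_t(0,\cdot)=0.
\end{cases}
\end{equation}
Here $\xi$ is a space-time white noise, normalised by $\E\,\xi(\phi)^2=\norm{\phi}_{L^2}^2$. The equation is understood in the sense of Gubinelli, Koch and Oh \cite{GKO}. Let
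\[
\psi(t)=\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\,\xi(t')\,\d t',
\]
and let $\psi_N$ be its truncation to frequencies at most $N$. The Wick power $\wick{\psi^j}$ is the limit of the Hermite polynomials $H_j(\psi_N;\sigma_N)$, where $\sigma_N(t)=\E\psi_N(t,x)^2$. One writes $u=\psi+v$, sets
\[
\wick{u^j}=\sum_{i=0}^j\binom ji\wick{\psi^i}\,v^{j-i},
\]
and requires that $v_{tt}-\Delta v=-\wick{u^3}$. Tolomeo \cite[Theorem 1.1]{To} proved that almost surely there is a unique global solution with $v\in C(\R_+;H^s_\loc)$, $\frac45<s<1$. Our main result describes this solution at large times.

\begin{Theorem}\label{main}
Let $u$ solve \eqref{SNLW}, let $\lambda=\sqrt{t\log t}$, and let $\eps>0$. As $t\to\infty$, the field
\[
x\longmapsto \lambda^{-1}u(t,\lambda^{-1}x)
\]
converges in law in $H^{-\eps}_\loc(\R^2)$. The limit is constant in $x$, and it takes each of the values
\[
+\frac{3}{\sqrt{8\pi}},\qquad -\frac{3}{\sqrt{8\pi}}
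\]
with probability $\frac12$.
\end{Theorem}

Under the same scaling, $\psi$ converges to a Gaussian constant of variance $\frac3{8\pi}$. The defocusing nonlinearity thus replaces a Gaussian law by a two-point law of three times the variance. On a fixed spatial scale we obtain the following rates of growth.

\begin{Theorem}\label{growth}
Let $u=\psi+v$ solve \eqref{SNLW}.
\begin{enumerate}[\normalfont(i)]
\item For every $\varphi\in C_c^\infty(\R^2)$, in probability,
\[
\lim_{t\to\infty}\frac1{t\log t}\int\wick{u^2}(t)\,\varphi=\frac3{4\pi}\int\varphi .
\]
\item For every ball $B\subset\R^2$,
\[
\lim_{A\to\infty}\liminf_{t\to\infty}\P\Big(A^{-1}\sqrt{t\log t}\le\norm{v(t)}_{L^2(B)}\le A\sqrt{t\log t}\Big)=1 .
\]
\end{enumerate}
\end{Theorem}

Global solutions were constructed on $\T^2$ by Gubinelli, Koch, Oh and Tolomeo \cite{GKOT}, and on $\R^2$ in \cite{To}. Both works use the $I$-method with a time-dependent cutoff, which gives a double exponential bound in time. In \cite[Remark 1.3]{GKOT} it is observed that one can expect polynomial growth at best, and that an improvement would require a different globalisation argument. The same issue is raised in \cite[Section 1.1]{To2}, and in \cite{CLL} for the beam equation. More is known when a damping term is added, because the Gibbs measure is then invariant. We refer to \cite{GKOT,OTWZ} for invariance, to \cite{To2} for ergodicity, and to \cite{BDL} for rates of convergence. Without damping the system is heated forever, and there is no equilibrium to which it could converge. We know of no earlier long-time asymptotics for a singular stochastic wave equation in this situation. Our results are restricted to zero initial data, and they hold in law or in probability. They do not describe the arrangement of the two signs at large scales.

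The constant in Theorem \ref{main} can be guessed as follows. The noise gives each Fourier mode the energy $\frac12$ per unit time, so the temperature at time $t$ is $T=t/2$. The Wick ordering subtracts the variance of a massless field with infrared cutoff $1/t$. The nonlinearity, however, produces a mass $m$ which is of order $\sqrt t$ up to logarithms. The two variances differ by
\[
\sigma\approx\frac{T}{2\pi}\log(mt)\approx\frac3{8\pi}t\log t .
\]
Hence $\wick{u^3}$ acts like $u^3-3\sigma u$, whose potential has two wells at $\pm\sqrt{3\sigma}$. In equilibrium, this is the mechanism of the phase transition of Glimm, Jaffe and Spencer \cite{GJS}. The difficulty is to show that an equation without damping settles in the wells.

The first step, in Section \ref{sec:work}, is to compare the law of the solution with a time-dependent measure of Gibbs type. The comparison is an infinite-dimensional form of Jarzynski's identity \cite{Ja}, in the Feynman--Kac formulation of \cite{HS}. It is related to the relative entropy method \cite{Yau} and to the use of renormalised energies in \cite{OT}. The reference measure is chosen so that all the ultraviolet divergences in the work cancel.

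In Section \ref{sec:free} we deduce an inequality of the form
\begin{equation}\label{mono}
t\,\frac{\d f}{\d t}\le -h+C\big(\log t+\sqrt{f_+}\big).
\end{equation}
Here $T^2f$ bounds the free energy per unit area in excess of the bottom of the wells, and $Th$ is the entropy per unit area relative to a massive Gaussian field. To pass from entropy to norms we use Talagrand's transport inequality \cite{Ta,FU}, together with estimates similar to those of the variational method \cite{BG}. These are collected in Section \ref{sec:gauss}.

In Section \ref{sec:wells} we show that $h$ is much larger than $\log t$ on average, unless $f=o(\log^2t)$. Two scenarios have to be excluded. In the first, the energy is stored in rare regions where the field is very large. We rule this out by a virial identity whose multiplier is a soft thresholding of $u$, an operation borrowed from statistics \cite{DJ}. In the second, the field remains near the top of the barrier. Its unstable modes must then be extremely small, and this costs entropy. Section \ref{sec:end} completes the proofs of the two theorems.

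\section{Stochastic convolution and reference measures}\label{sec:gauss}

We fix a large time $t_*$ at which the solution is to be described, and we set
\[
L=t_*^2,\qquad \Lambda=e^{\sqrt{\log t_*}},\qquad t_0=\Lambda^{-1},\qquad M=e^{\Lambda}.
\]
Thus $\Lambda$ grows more slowly than every power of $t_*$, and $M$ grows faster than every power. Constants do not depend on $t_*$, and $o(1)$ refers to $t_*\to\infty$. For $0<t\le t_*$ we write
\[
T=t/2,\qquad m=\max(\Lambda,\sqrt T).
\]

We localize \eqref{SNLW} by posing it on $\T=(\R/L\Z)^2$. The domain of dependence of $[0,t_*]\times B(x,t_*)$ fits in one period. In this region the periodic noise, its stochastic convolution and the Wick powers have the same joint law as on the plane, since the Wick powers do not depend on the regularisation. We can therefore apply global well-posedness and finite speed of propagation \cite[Theorem 1.1 and Proposition 5.1]{To}. The periodic problem has almost surely a unique solution with
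\[
\vec v=(v,v_t)\in C([0,t_*];\H^{9/10}),\qquad \H^s=H^s\times H^{s-1},
\]
and on $[0,t_*]\times B(0,t_*)$ it has the law of the solution on the plane. From now on $u$, $\psi$ and $v$ are the periodic objects.

Fix a real orthonormal Fourier basis of $L^2(\T)$, indexed by $n\in(2\pi/L)\Z^2$. Given a pair $\vec u=(u,u_t)$, put
\[
r=u_t-\frac{u}{2t},\qquad X_n=T^{-1/2}\big(\sqrt{t^{-2}+|n|^2}\,q_n,\ r_n\big)\in\R^2,
\]
where $q_n,p_n,r_n$ are the coefficients of $u,u_t,r$. If $t\ge t_0$, we call a mode \emph{low} when $|n|\le M$. If $t<t_0$, no mode is low. The other modes are \emph{high}. We denote by $\Pi$ the projection on the low modes, and by $\Pi_N$ the projection on $\{|n|\le N\}$.

The \emph{reference measure} $\mu_t$ is the following centred Gaussian law for $\vec u$. The modes are independent. The high modes are distributed as those of $\vec\psi(t)$. For a low mode, $q_n$ and $r_n$ are independent, with variances $T/(m^2+|n|^2)$ and $T$. We use square brackets for Wick products with respect to $\mu_t$. Set
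\[
\sigma_{\rm low}=\E(\Pi\psi(t,x))^2,\qquad
\sigma=\sigma_{\rm low}-\int(\Pi u(x))^2\,\d\mu_t,\qquad
\gamma=\sigma_{\rm low}'-\sigma_{\rm low}/t .
\]
The two Wick orderings are related by
\begin{equation}\label{reorder}
\wick{u^2}=[u^2]-\sigma,\qquad \wick{u^3}=[u^3]-3\sigma u,\qquad \wick{u^4}=[u^4]-6\sigma[u^2]+3\sigma^2 .
\end{equation}
We also define
\[
\V_t=\frac14\int_\T\wick{u^4}-\frac{m^2}2\int_\T[(\Pi u)^2].
\]

\begin{Lemma}\label{cov}\leavevmode
\begin{enumerate}[\normalfont(i)]
\item For $\vec u=\vec\psi(t)$, the covariance matrix $\Sigma_n$ of $X_n$ satisfies $\Sigma_n\ge cI$ and $|\Sigma_n-I|\lesssim(1+t|n|)^{-1}$.
\item For $t_0\le t\le t_*$, we have $\sigma=\frac T{2\pi}\log(mt)+O(T)$ and $\gamma=O(1)$.
\item Let $Z$ be the Wick product of $1\le i\le4$ jointly stationary centred Gaussian fields on $\T$, whose Fourier coefficients have variance $O(T/(a^2+|n|^2))$ for some $a\ge1$. Then the coefficients of $Z$ satisfy
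\[
\E Z_n^2\lesssim \frac{T^i\log^{i-1}(2+|n|/a)}{a^2+|n|^2}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) With $\varrho=t|n|$, the It\^o isometry gives
\[
\E q_n^2=\frac T{|n|^2}\Big(1-\frac{\sin2\varrho}{2\varrho}\Big),\qquad
\E q_np_n=\frac{\sin^2\varrho}{2|n|^2},\qquad
\E p_n^2=T\Big(1+\frac{\sin2\varrho}{2\varrho}\Big).
\]
Hence $\Sigma_n$ is a continuous function of $\varrho\in[0,\infty)$ alone, equal to $I+O(1/\varrho)$. It is never singular, because $\sin(t'|n|)/|n|$ and $\cos(t'|n|)$ are linearly independent functions of $t'$.

(ii) We have
\[
\sigma_{\rm low}=\frac{t^3}{L^2}\sum_{|n|\le M}\frac1{2\varrho^2}\Big(1-\frac{\sin2\varrho}{2\varrho}\Big),\qquad
\gamma=\frac{t^2}{L^2}\sum_{|n|\le M}\frac1{\varrho^2}\Big(\frac{\sin2\varrho}{4\varrho}-\frac{\cos2\varrho}2\Big).
\]
Both summands and their derivatives in $\varrho$ are $O((1+\varrho)^{-2})$. Since $t\log(Mt)\le L$, replacing the sums by integrals produces errors $O(t)$ and $O(1)$ respectively. The first integral is $\frac T{2\pi}\log(Mt)+O(T)$. The second is bounded, because $\int_1^\infty\cos(2\varrho)\,\d\varrho/\varrho$ converges. In the same way, the variance of $\Pi u(x)$ under $\mu_t$ is $\frac T{2\pi}\log(M/m)+O(T)$.

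(iii) By Wick's theorem and Cauchy--Schwarz, $\E Z_n^2$ is bounded by a constant times the $i$-fold convolution of $T/(a^2+|n|^2)$ with respect to the measure $L^{-2}\sum_n$. Each convolution costs one logarithm.
\end{proof}

For a random field $X$ on $\T$ we write
\[
\av X=\E\fint_\T X,\qquad \norm X_p=\av{|X|^p}^{1/p}.
\]
We use smooth Littlewood--Paley operators $P_K$, $K\in\{m,2m,4m,\dots\}$, with $\sum_KP_K^2=1$. The operator $P_m$ covers the frequencies $|n|\lesssim m$. Relative entropy is denoted by $H(\nu|\mu)$.

\begin{Proposition}\label{static}
Let $t_0\le t\le t_*$, and let $\nu$ be a probability measure with $H:=H(\nu|\mu_t)<\infty$ and $\V_t\in L^1(\nu)$. Then a pair with law $\nu$ can be written as $\vec u=(\Phi,\Phi_1)+(\theta,\theta_1)$, where $(\Phi,\Phi_1)$ has law $\mu_t$ and
\begin{equation}\label{transport}
\norm{\nabla\theta}_2^2+m^2\norm\theta_2^2+\norm{\theta_1}_2^2\lesssim TL^{-2}H .
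\end{equation}
The number $D=(m^4+\sigma^2+TL^{-2}H+\norm\theta_4^4)^{1/4}$ is finite, and the following hold.
\begin{enumerate}[\normalfont(i)]
\item Let $1\le i\le4$. Let $F$ be a product of $0\le j\le3$ random fields $\vartheta$, each satisfying $\norm\vartheta_4+\norm{\nabla\vartheta}_2^{1/2}\lesssim D$. If $g$ is a random field with $|g|+D^{-1}|\nabla g|\lesssim1$, then
\[
|\av{[\Phi^i]Fg}|\lesssim m^{i-1/4}D^{j+1/4}.
\]
By duality, $\norm{\varphi*([\Phi^i]F)}_1$ obeys the same bound if $\norm\varphi_{L^1}+D^{-1}\norm{\nabla\varphi}_{L^1}\lesssim1$.
\item For $j=2,4$, we have $\big|\av{[u^j]}-\norm\theta_j^j\big|\lesssim m^{3/4}D^{j-3/4}$.
\item For $j=2,4$,
\[
\E\Big|\fint\wick{u^j}\Big|\lesssim D^j,\qquad
\E\Big|\fint[(\Pi u)^2]\Big|\lesssim D^2,\qquad
\E\Big|\fint u\,\Pi r\Big|\lesssim\Lambda^{1/2}D^3 .
\]
\item We have $cD^4\le L^{-2}(TH+\E\V_t)+C(m^4+\sigma^2)$.
\end{enumerate}
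\end{Proposition}

\begin{proof}
Talagrand's inequality \cite{Ta,FU} gives a coupling of $\nu$ and $\mu_t$ for which the expected squared Cameron--Martin norm of the difference is at most $2H$. Since $mt\ge1$, the covariance of $(q_n,p_n)$ under $\mu_t$ is bounded by $CT\operatorname{diag}((m^2+|n|^2)^{-1},1)$. This gives \eqref{transport}. Since $\nu\ll\mu_t$ and $\theta\in H^1$, we have almost surely
\begin{equation}\label{binomial}
[u^j]=\sum_i\binom ji[\Phi^i]\,\theta^{j-i}.
\end{equation}
The estimates below also hold before taking expectations, with random constants that have all moments. In that form, the proof of (iv) shows that $\norm\theta_4<\infty$. So we may assume $D<\infty$.

(i) By Lemma \ref{cov}(iii) and hypercontractivity, $\norm{P_K[\Phi^i]}_p\lesssim_p m^i(K/m)^{1/8}$ for all $p<\infty$. By H\"older's inequality, $\norm{Fg}_{4/j}\lesssim D^j$ and $\norm{\nabla(Fg)}_{4/(j+1)}\lesssim D^{j+1}$. Interpolating, we get
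\[
\norm{P_K(Fg)}_{4/(j+1/4)}\lesssim D^j(D/K)^{1/4}.
\]
We pair $P_K[\Phi^i]$ with $P_K(Fg)$ and sum over $K$.

(ii) This follows from (i) and \eqref{binomial}.

(iii) For the first bound, use \eqref{reorder} and \eqref{binomial}, and apply (i) with $g$ a random sign. The second is proved in the same way, with $\Pi\Phi$ in place of $\Phi$. For the third, write $r=r^\Phi+r^\theta$. We have $\norm{r^\theta}_2+\|(m^2-\Delta)^{1/2}\theta\|_2\lesssim D^2$ and
\[
\norm{\Pi\Phi}_2^2+\|(m^2-\Delta)^{-1/2}\Pi r^\Phi\|_2^2\lesssim T\log M\le\Lambda m^2 .
\]
Moreover $\E|\fint\Phi\,\Pi r^\Phi|^2\lesssim L^{-2}T^2\Lambda$ by independence. The bound follows from Cauchy--Schwarz.

(iv) By \eqref{reorder}, (ii) and (iii),
\[
L^{-2}\E\V_t\ge\tfrac14\norm\theta_4^4-C\big(m^{3/4}D^{13/4}+|\sigma|D^2\big).
\]
We conclude by Young's inequality.
\end{proof}

\section{A work inequality for the localized equation}\label{sec:work}

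Given $\vec u$, let $z$ be the field with coefficients $z_n=0$ on the low modes and
\[
z_n=T^{1/2}\big((I-\Sigma_n^{-1})X_n\big)_2
\]
on the high modes. By Lemma \ref{cov}(i),
\begin{equation}\label{zbound}
|z_n|\lesssim t^{-1}|q_n|+(1+t|n|)^{-1}|p_n| .
\end{equation}
Thus $tz$ has the same regularity as $u$. We write $z=z^\psi+z^v$ according to $\vec u=\vec\psi+\vec v$. We define $\wick{u^3z}$ as the limit of
\[
H_3(\Pi_Nu;\sigma_N)\,\Pi_Nz-3\,\E[\psi_N\Pi_Nz^\psi]\,H_2(\Pi_Nu;\sigma_N).
\]
For the solution, this limit is $\wick{u^3}z^v+\sum_i\binom3i\wick{\psi^iz^\psi}v^{3-i}$. Set
\begin{equation}\label{rates}
\RR_1=\frac1T\int_\T\Big(\frac1{4t}\wick{u^4}-\frac32\gamma\wick{u^2}+\frac1{4t^2}u\,\Pi r\Big),
\qquad
\RR_2=\frac1T\int_\T\wick{u^3z}.
\end{equation}
At time $t_0$ the reference measure jumps from $\mu_{t_0-}$, the law of $\vec\psi(t_0)$, to $\mu_{t_0}$. We put
\[
\J=\log\frac{\d\mu_{t_0-}}{\d\mu_{t_0}}-\frac{m^2}{2T}\int_\T[(\Pi u)^2],
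\]
evaluated at $t=t_0$. This is a function of finitely many modes. The \emph{work} done on the solution is
\[
\W_t=\int_0^t(\RR_1+\RR_2)\,\d t'+\1_{t\ge t_0}\,\J(\vec u(t_0)).
\]

Let us check that the integral converges at $0$. For $t<t_0$, each of $t^2\RR_1$, $t^2\RR_2$ and $\V_t$ is a finite linear combination of terms $\int ZF$. Here $Z$ is a Wick product of $i$ factors among $\psi,tz^\psi$. The function $F$ is a product of $4-i$ factors among $v,tz^v$, and at most one of these is $tz^v$. Lemma \ref{cov}(iii) with $a=1$, the bound \eqref{zbound} and the Sobolev product estimates give
\begin{equation}\label{layer}
\E\norm Z_{H^{-1/10}(\T)}^2\lesssim t^iL^2,\qquad
\norm F_{H^{1/10}(\T)}\lesssim L\sup_B\norm{\vec v(t)}_{\H^{9/10}(B)}^{4-i},
\end{equation}
where $B$ ranges over the unit balls. Since $\vec v(t)=O(t)$ in $\H^{9/10}$, every term is of order $t^2$ or smaller.

\begin{Proposition}\label{work}
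For $0<t\le t_*$, and also for $t=t_0-$, every measurable $F\ge0$ satisfies
\begin{equation}\label{jarzynski}
\E\Big[e^{\V_t(\vec u(t))/T-\W_t}\,F(\vec u(t))\Big]\le\int F\,\d\mu_t .
\end{equation}
\end{Proposition}

In particular, the law of $\vec u(t)$ is absolutely continuous with respect to $\mu_t$. The Wick polynomials of the solution and those defined under $\mu_t$ are limits in probability of the same cylinder functionals, so they agree.

\begin{proof}
\emph{Step 1: a Feynman--Kac inequality.} Fix $N>M$. On the range of $\Pi_N$, consider the system
\begin{equation}\label{galerkin}
\d q=p\,\d t,\qquad \d p=(\Delta q-\nabla U)\,\d t+\d W,\qquad U(t,q)=\frac14\int_\T H_4(q;\sigma_N(t)),
\end{equation}
where $\d W=\Pi_N\xi\,\d t$ and $\nabla U$ is the gradient in $q$. Given a smooth function $\rho_t=e^{-\Psi}$ on phase space, for $t_1\le t\le t_2$, let
\begin{equation}\label{generalR}
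\RR=\partial_t\Psi+p\cdot\nabla_q\Psi+(\Delta q-\nabla U)\cdot\nabla_p\Psi+\tfrac12|\nabla_p\Psi|^2-\tfrac12\Delta_p\Psi .
\end{equation}
This means that $\partial_t\rho=\mathcal L^*\rho-\RR\rho$, where $\mathcal L$ is the generator of \eqref{galerkin}.

Gronwall's inequality for the energy of $(q,p-W)$ excludes blowup in both time directions. Hence, for each path of $W$, the flow $\mathsf X$ from $t_1$ to $t_2$ is a diffeomorphism, and it preserves Lebesgue measure. The inverse flow, run backwards from $t_2$, is a diffusion with generator $\mathcal L^*$. By It\^o's formula, $\exp(-\int_t^{t_2}\RR)\rho_t$ is a positive local martingale along this diffusion. Therefore $\E[e^{-\int\RR}\rho_{t_1}(\mathsf X^{-1}x)]\le\rho_{t_2}(x)$. We multiply by $F(x)$, integrate and change variables to obtain
\begin{equation}\label{FK}
\int\E\Big[e^{-\int_{t_1}^{t_2}\RR}F(\mathsf Xx)\Big]\rho_{t_1}(x)\,\d x\le\int F\rho_{t_2}.
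\end{equation}

\emph{Step 2: computation of $\RR$.} We take $\Psi=U/T+\sum_nQ_n$. For a high mode, $e^{-Q_n}$ is the density of that mode of $\vec\psi(t)$. It solves the linear Fokker--Planck equation, so it contributes nothing to the part of \eqref{generalR} that does not involve $U$. For a low mode we take
\[
Q_n=\frac{r_n^2+|n|^2q_n^2}{2T}+\log T+\text{const}.
\]
Its contribution to that part of \eqref{generalR}, multiplied by $T$, is
\begin{multline*}
\Big(-\frac{r_n^2+|n|^2q_n^2}{2t}+\frac{q_nr_n}{2t^2}+\frac12\Big)
+\Big(r_n+\frac{q_n}{2t}\Big)\Big(|n|^2q_n-\frac{r_n}{2t}\Big)\\
-|n|^2q_nr_n+\frac{r_n^2}t-\frac12=\frac{q_nr_n}{4t^2}.
\end{multline*}
For every mode, $p_n-T\partial_{p_n}Q_n=q_n/(2t)+z_n$. Recall that $\partial_\sigma H_4=-6H_2$ and $xH_3=H_4+3\sigma H_2$. The terms of $T\RR$ that involve $U$ are thus
\[
\partial_tU-\frac Ut+\int H_3\Big(\frac q{2t}+z\Big)
=\frac Ut-\frac32\Big(\sigma_N'-\frac{\sigma_N}t\Big)\int H_2+\int H_3z .
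\]
Under the law of $\vec\psi$, the first component of $X_n$ is uncorrelated with the second component of $\Sigma_n^{-1}X_n$. On high modes we therefore have $\E q_nz_n=\E q_nr_n=\frac12(\partial_t-t^{-1})\E q_n^2$, and so
\[
3\,\E[\psi_N\Pi_Nz^\psi]=\tfrac32\big(\sigma_N'-\sigma_N/t-\gamma\big).
\]
It follows that $\RR$ is the truncated version of $\RR_1+\RR_2$.

\emph{Step 3: normalisation.} In this step $\mu_t$ and $\V_t$ are truncated at frequency $N$. For $t<t_0$ we have $\rho_t=e^{-\V_t/T}\mu_t$. For $t\ge t_0$,
\[
\log\frac{\d\rho_t}{\d\mu_t}=-\frac{\V_t}T+\frac12\sum_{|n|\le M}\Big(\frac{m^2}{m^2+|n|^2}-\log(m^2+|n|^2)\Big)+\text{const}.
\]
The sum is decreasing in $m$. We choose the constant so that $\rho_{t_0}=e^{-\V_{t_0}/T}\mu_{t_0}$. Then $\rho_{t_0}=e^{-\J}\rho_{t_0-}$, and $\rho_t\le e^{-\V_t/T}\mu_t$ for all $t$.

\emph{Step 4: limits.} Start \eqref{galerkin} at a small time $t_1$ from $\Pi_N\vec\psi(t_1)$, with the initial weight $e^{-U/T}$. Apply \eqref{FK} before and after $t_0$, using the Markov property, with $Fe^{\V_t/T}$ in place of $F$. For fixed $N$ and small $t$ we have $q=O(t)$, $p=O(1)$ and $\sigma_N=O(t^3)$. Hence $\RR$ is bounded near $t=0$, and the initial weight tends to $1$ as $t_1\to0$. Fatou's lemma gives \eqref{jarzynski} for the solution $\psi_N+v^N$ of \eqref{galerkin} with zero data.

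The Wick powers of $\psi_N$ converge in probability in $C([0,t_*];W^{-1/20,\infty})$, see \cite{GKO}. The nonlinearity is a locally Lipschitz function of these powers and of $v\in H^{9/10}$, with values in $H^{-1/10}$. Since $v$ exists on $[0,t_*]$, Gronwall's inequality shows that $\vec v^N\to\vec v$ in $C([0,t_*];\H^{9/10})$ in probability. The truncated versions of $\V_t$ and $\W_t$ then converge in probability, where near $t=0$ we use \eqref{layer}. A second application of Fatou's lemma gives \eqref{jarzynski} for bounded continuous cylinder functions $F\ge0$, and hence for all measurable $F\ge0$.
\end{proof}

\section{Free energy estimate for the localized equation}\label{sec:free}

The term $\RR_2$ is small, but it is not controlled linearly by the entropy. We first remove an event of small probability on which it may be large.

\begin{Lemma}\label{good}
There is a constant $C_0$ such that the event $\Omega_*$ defined by
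\[
\W_{t_0}\le\Lambda^{C_0}L^2,\qquad
\sup_{t_0\le t\le t_*}\W_t\le t_*^{C_0},\qquad
\int_{t_0}^{t_*}|\RR_2|\,\d t\le1,\qquad
\norm{v(t_*)}_{H^{9/10}(\T)}\le t_*^{C_0}
\]
has probability $1-o(1)$. Moreover, $\E[\1_{\Omega_*}(|\RR_1|+|\V_t|)]$ is a bounded function of $t\in[t_0,t_*]$.
\end{Lemma}

\begin{proof}
\emph{Times up to $t_0$.} By hypercontractivity and a union bound, outside an event of probability $O(L^2e^{-\Lambda^c})$ we have
\[
\sup_{t\le1}\|\wick{\psi^j}(t)\|_{W^{-1/20,\infty}(B)}\le\Lambda^{1/2}
\]
for all $j\le3$ and all balls $B$ of radius $3$. The fixed point argument and finite speed of propagation \cite[Propositions 3.1 and 5.1]{To} then give $\norm{\vec v(t)}_{\H^{9/10}(B)}\lesssim\Lambda^{1/2}t$ for $t\le t_0$ and all unit balls. By \eqref{layer} and Markov's inequality, there is an event $\Omega_0$ of probability $1-o(1)$ on which
\[
|\W_{t_0-}|+|\V_{t_0-}|/T+\int_0^{t_0}\|\wick{u^3}\|_{H^{-1/10}}\,\d t\le\Lambda^CL^2 .
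\]

At time $t_0$ we have $m=1/t_0$, so the low $X_n$ are standard Gaussians under $\mu_{t_0}$. By Lemma \ref{cov}(i), $\J$ is a sum over $|n|\le M$ of quadratic polynomials in $X_n$. Their quadratic parts are $O((1+t_0|n|)^{-1})$, and their means under $\mu_{t_0-}$ are $O((1+t_0|n|)^{-2})$. For a small constant $c>0$ it follows that
\[
\log\int e^{c\J}\,\d\mu_{t_0-}\lesssim\sum_{|n|\le M}(1+t_0|n|)^{-2}\lesssim\Lambda^3L^2 .
\]
By \eqref{jarzynski} at time $t_0-$, we get $\E[\1_{\Omega_0}e^{c\J}]\le\exp(\Lambda^CL^2)$. Markov's inequality gives the bound on $\W_{t_0}$.

\emph{Times after $t_0$.} Define the functional
\[
Y_t=t|\RR_1|+\frac{|\V_t|}T+\big(M^{1/4}|\RR_2|\big)^{1/2}+\big(t_*^{-10}\|\wick{u^3}\|_{H^{-1/10}}\big)^{1/2}.
\]
Under $\mu_t$ we have $\wick{u^3z}=[u^3z]-3\sigma[uz]$, and $z$ contains only frequencies above $M$. The computation in Lemma \ref{cov}(iii) therefore gives $\norm{\RR_2}_{L^2(\mu_t)}\le t_*^CM^{-1/2}$. It also bounds $\|\wick{u^3}\|_{H^{-1/10}}$ by $t_*^5$ in $L^2(\mu_t)$. By hypercontractivity, the exponential of the sum of the last two terms of $Y_t$ has $\mu_t$-integral at most $2$. Thus the mean of this sum under any probability measure $\nu$ is at most $H(\nu|\mu_t)+1$.

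We estimate the first two terms of $Y_t$ by Proposition \ref{static}(iii) and (iv), using
\begin{equation}\label{young}
\Lambda^{1/2}D^3/t\le D^4+\Lambda^6 .
\end{equation}
For every $\nu$ with bounded density with respect to $\mu_t$, we obtain
\[
c\int Y_t\,\d\nu\le H(\nu|\mu_t)+\frac1T\int\V_t\,\d\nu+t_*^C .
\]
By the Gibbs variational principle, $\int e^{cY_t-\V_t/T}\d\mu_t\le\exp(t_*^C)$. Proposition \ref{work} now gives
\begin{equation}\label{expY}
\E\,e^{cY_t-\W_t}\le\exp(t_*^C).
\end{equation}

Let $Z_t=(cY_t-\W_t)_+$. By \eqref{expY} and Markov's inequality, $\int_{t_0}^{t_*}Z_t^2\,\d t\le t_*^C$ with probability $1-o(1)$. We also have
\[
\W_t'\le Y_t/t+M^{-1/4}Y_t^2,\qquad cY_t\le(\W_t)_++Z_t .
\]
As long as $\W_t\le M^{1/16}$, the integral of $M^{-1/4}Y_t^2$ is at most $1$, and Gronwall's inequality gives $\W_t\le(t_*/t_0)^{1/c}t_*^C$. This is smaller than $M^{1/16}$, so the bound holds up to time $t_*$. Consequently $\int_{t_0}^{t_*}Y_t^2\,\d t$ is bounded by a power of $t_*$. This proves the bound on $\RR_2$ and, by Duhamel's formula, the bound on $v(t_*)$. The last assertion follows from \eqref{expY}.
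\end{proof}

Let $\Q=\P(\,\cdot\,|\Omega_*)$, and let $\nu_t$ be the law of $\vec u(t)$ under $\Q$. Both are invariant under spatial translations. For $t\ge t_0$, define
\[
\Gamma(t)=\Lambda^{C_0}+2+L^{-2}\int_{t_0}^t\E_\Q\RR_1\,\d t' .
\]
Apply \eqref{jarzynski} to $e^F$ with $F$ bounded, restrict the expectation to $\Omega_*$, and use Jensen's inequality. Taking the supremum over $F$, we find
\begin{equation}\label{secondlaw}
H(\nu_t|\mu_t)+\E_\Q\V_t/T\le\E_\Q\W_t-\log\P(\Omega_*)\le L^2\Gamma(t).
\end{equation}

From now on, expectations are taken under $\Q$ unless stated otherwise. The symbols $\Phi$, $\theta$ and $D$ refer to Proposition \ref{static} applied to $\nu_t$. This decomposition is used only at fixed times, to estimate expectations of functionals of $\vec u(t)$.

For $t\ge2\Lambda^2$ we have $m^2=T$, and Lemma \ref{cov}(ii) becomes
\begin{equation}\label{sigma}
\sigma=T(\ell+O(1)),\qquad \ell:=\frac3{4\pi}\log t .
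\end{equation}
We introduce the normalised entropy, potential energy and free energy bound,
\[
h=\frac{H(\nu_t|\mu_t)}{L^2T},\qquad
e=\frac{\av{\wick{u^4}}}{4T^2}+\frac32\ell^2,\qquad
f=\frac\Gamma T+\frac32\ell^2,
\]
and we put $\beta=\ell+\sqrt{f_+}$.

\begin{Lemma}\label{ODE}
For $t_*^{1/2}\le t\le t_*$, we have $f\le\Lambda^C$, $D^2\lesssim T\beta$, and
\begin{align}
h+e&\le f+C\beta,\label{a}\\
e&\ge\tfrac14T^{-2}\norm{\theta^2-3\sigma}_2^2-C\beta^{13/8},\label{b}\\
tf'&\le e-f+C\beta.\label{c}
\end{align}
\end{Lemma}

Note that \eqref{a} and \eqref{c} together give \eqref{mono}.

\begin{proof}
For all $t\ge t_0$, Proposition \ref{static}(iv) and \eqref{secondlaw} give $D^4\lesssim T\Gamma_++m^4+\sigma^2$. By \eqref{rates}, Lemma \ref{cov}(ii) and Proposition \ref{static}(iii),
\begin{equation}\label{Gamma}
tT\,\Gamma'=\tfrac14\av{\wick{u^4}}+O\big(TD^2+\Lambda^{1/2}D^3/t\big).
\end{equation}
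On $[t_0,2\Lambda^2]$ these bounds and \eqref{young} imply $t\Gamma'\le C\Gamma_++\Lambda^C$. Hence $\Gamma(2\Lambda^2)\le\Lambda^C$, for a larger $C$.

Let $t\ge2\Lambda^2$. The bound on $D$ now reads $D^2\lesssim T\beta$. Inequality \eqref{a} follows from \eqref{secondlaw} and Proposition \ref{static}(iii). Inequality \eqref{b} follows from \eqref{reorder}, \eqref{sigma}, Proposition \ref{static}(ii) and the identity
\[
\theta^4-6\sigma\theta^2+3\sigma^2=(\theta^2-3\sigma)^2-6\sigma^2 .
\]
From \eqref{Gamma} we get $tf'\le e-f+C\beta+C\beta^2/t$. By \eqref{a}, the right-hand side is $O(\beta+\beta^2/t)$ from above. Since $\log t_*\le\Lambda$, Gronwall's inequality gives $f\le\Lambda^C$ up to time $t_*$. For $t\ge t_*^{1/2}$ we then have $\beta\le t$, and \eqref{c} follows.
\end{proof}

\section{Relaxation to the wells}\label{sec:wells}

The aim of this section is the following statement.

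\begin{Proposition}\label{relax}
At time $t=t_*$ we have $D^2\lesssim t_*\log t_*$ and
\[
\norm{\nabla\theta}_2+\norm{\theta^2-3\sigma}_2=o(t_*\log t_*).
\]
\end{Proposition}

We work on windows $I=[t_1,2t_1]\subset[t_*^{1/2},t_*]$, and a bar denotes the time average over $I$. On such a window $\ell$ is comparable to $\log t_*$. By \eqref{mono},
\[
\sup_I\beta\lesssim\beta_1:=\beta(t_1).
\]
We measure how far the field falls short of the wells by
\[
\alpha(t)=\Big(1-\frac{\av{[u^2]}}{3\sigma}\Big)_+ .
\]
Proposition \ref{static}(ii) gives $\alpha\le1+C\beta^{5/8}/\ell$.

\begin{Lemma}[Virial estimate]\label{virial}
On every window, $\bar e\le C\big(\bar h+\ell^2\bar\alpha+\beta_1^{13/8}\big)$.
\end{Lemma}

\begin{proof}
In this proof we freeze $m$ and the operators $P_K$ at time $t_1$, which affects only constants. We write $u_K=P_Ku$, and similarly for other fields. Let
\[
b_K=m(K/m)^{1/7},\qquad g_K(x)=\operatorname{sgn}(x)(|x|-b_K)_+,\qquad G=\sum_KP_K\,g_K(u_K).
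\]
We first take the sum over finitely many $K$, and let their number tend to infinity at the end. All the bounds below are uniform in this truncation.

We have $\int g_K(u_K)\Delta u_K\le0$, because $g_K$ is nondecreasing. The equation therefore gives
\begin{equation}\label{virid}
\int_I\int_\T G\wick{u^3}\le\int_I\int_\T\sum_K\1_{|u_K|>b_K}(\partial_tu_K)^2
-\Big[\sum_K\int_\T g_K(u_K)\,\partial_tu_K\Big]_{t_1}^{2t_1}+\mathcal M,
\end{equation}
where $\mathcal M=\int_I\int_\T G\,\xi$ is an It\^o integral.

\emph{The kinetic term.} The Gaussians $\Phi_K(x)$ and $K^{-1}\Phi_{1,K}(x)$ have standard deviation $O(m)$. They exceed $b_K/2$ in absolute value with probability $O(\exp(-c(K/m)^{2/7}))$. If neither of them does, then $\1_{|u_K|>b_K}\Phi_{1,K}^2\le K^2\theta_K^2$. With \eqref{transport}, this yields
\begin{equation}\label{kinetic}
\sum_K\av{\1_{|u_K|>b_K}(\partial_tu_K)^2}\lesssim\sum_K\big(\norm{\theta_{1,K}}_2^2+K^2\norm{\theta_K}_2^2\big)+m^4\lesssim T^2(h+1).
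\end{equation}

\emph{The left-hand side.} Write $G=\theta+\zeta$, where $\zeta=\sum_KP_K\zeta^K$ and $\zeta^K=g_K(u_K)-\theta_K$. Since $0\le g_K'\le1$ and $|g_K(x)-x|\le b_K$, we have
\[
|\zeta^K|\le\min(|\theta_K|,2b_K)+|g_K(\Phi_K)| .
\]
By \eqref{transport} and the Gaussian tail bound, $\norm{\nabla\zeta}_2\lesssim D^2$. Using $\norm{\theta_K}_2\lesssim D^2/K$, we also get
\[
\norm\zeta_4\lesssim m+\sum_K\min\big(m(K/m)^{1/7},\,D(m/K)^{3/7}\big)\lesssim m^{3/4}D^{1/4}.
\]
Thus $G$ is an admissible factor in Proposition \ref{static}(i). By \eqref{reorder}, \eqref{binomial} and Proposition \ref{static}(ii),
\[
\av{G\wick{u^3}}=\norm\theta_4^4-3\sigma\norm\theta_2^2+O(m^{3/4}D^{13/4})
=\av{[u^4]-3\sigma[u^2]}+O(T^2\beta_1^{13/8}).
\]

\emph{The remaining terms.} By \eqref{kinetic} and Cauchy--Schwarz, each boundary term in \eqref{virid} has expectation $O(L^2D^3)$. Under $\P$, the exponential of $\mathcal M-\frac12\int_I\int_\T G^2$ has mean at most $1$. By Jensen's inequality,
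\[
\E_\Q\mathcal M\le\log2+\frac12\,\E_\Q\int_I\int_\T G^2\lesssim|I|L^2T\beta_1 .
\]

We take expectations in \eqref{virid} and divide by $|I|L^2$. The result is
\[
\fint_I\av{[u^4]-3\sigma[u^2]}\,\d t\le Ct_1^2\big(\bar h+\beta_1^{13/8}\big).
\]
Finally, \eqref{reorder} and \eqref{sigma} give
\[
4T^2e\le\av{[u^4]-3\sigma[u^2]}+9\sigma^2\alpha+CT^2\ell .
\]
By \eqref{b}, $e+C\beta_1^{13/8}\ge0$ on $I$. We may therefore replace the weight $T^2$ by a multiple of $t_1^2$ when averaging, and the lemma follows.
\end{proof}

\begin{Lemma}[Instability of the barrier]\label{instability}
Let $A\ge1$ and $0<\eta<1$. If $t_*$ is large enough, then every window on which $\beta_1\le A\ell$ and $\bar h\le A\ell$ satisfies $\bar\alpha\le3\eta$.
\end{Lemma}

\begin{proof}
Constants may depend on $A$. All limits are taken as $t_*\to\infty$, and they are uniform over the windows in the statement.

\emph{Step 1: rescaling.} Let $\tau$ be uniformly distributed on $[t_1,2t_1-1]$ and independent of the noise. In this proof $\Q$ and $\E$ include the average over $\tau$. With $T$ and $\ell$ evaluated at $\tau$, set
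\[
\kappa=\sqrt{3T\ell},\qquad \eps=\sqrt T/\kappa=(3\ell)^{-1/2}.
\]
On $I$ we have $D\sim\kappa$ and $m\sim\eps\kappa$, and $\eps\to0$. Fix $R\ge1$. The subscript $\le$ denotes a smooth Fourier cutoff with values in $[0,1]$, equal to $1$ for $|n|\le R\kappa$ and to $0$ for $|n|\ge2R\kappa$. The subscript $>$ denotes its complement. Define
\[
w(s,x)=T^{-1/2}u_\le(\tau+s/\kappa,\,x/\kappa),\qquad w_0=w(0,0).
\]
For bounded $s\ge0$, the time $\tau+s/\kappa$ lies in $I$ and has density $O(1/|I|)$. By \eqref{transport}, the hypotheses and translation invariance, at every such point $(s,x)$ we have
\begin{equation}\label{wbounds}
\E(\eps w)^4\lesssim1,\qquad \E|\nabla_x^k\nabla_{s,x}w|^2\le C_{R,k}\quad(k\ge0).
\end{equation}
Fix $S\ge1$. Sobolev's inequality on unit squares then shows that
\[
\Xi_S=\sup_{0\le s\le S,\ x\in\R^2}(1+|x|)^{-3}|w(s,x)-w_0|
\]
satisfies $\E\,\Xi_S^2\le C_{R,S}$.

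Let $\chi$ be smooth on $[0,S]\times\R^2$ and Schwartz in $x$, with spatial frequencies of modulus at most $\frac12$. Denote by $(\cdot,\cdot)$ the pairing in $x$. We claim that
\begin{equation}\label{approx}
\Big[(w_s,\chi)-(w,\chi_s)\Big]_0^S+\int_0^S\Big((w,\chi_{ss}-\Delta\chi-\chi)+\eps^2(w^3,\chi)\Big)\d s=\mathrm{Err},
\end{equation}
where
\begin{equation}\label{err}
\limsup\E|\mathrm{Err}|\le CR^{-1}\norm\chi_{L^1([0,S]\times\R^2)} .
\end{equation}

To see this, divide the equation $u_{tt}-\Delta u+[u^3]-3\sigma u=\xi$ by $\kappa^2\sqrt T$, rescale it, and test it against $\chi$. The noise contributes $O((T\kappa)^{-1/2}\norm\chi_{L^2})$ in mean, because $\Q\le2\P$. By \eqref{sigma}, replacing $3\sigma$ by $\kappa^2$ costs $O(\eps^2\E|w|)=O(\eps)$. It remains to show that, whenever $\norm\varphi_{L^1}+\kappa^{-1}\norm{\nabla\varphi}_{L^1}\lesssim1$,
\begin{equation}\label{cubic}
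\norm{\varphi*([u^3]-u_\le^3)}_1\lesssim\kappa^2m\Big(\frac{(1+h/\ell)^{1/2}}R+o(1)\Big).
\end{equation}

Expand $[u^3]$ by \eqref{binomial}. By Proposition \ref{static}(i), the terms with $[\Phi^2]$ and $[\Phi^3]$ contribute $O(m^{7/4}\kappa^{5/4})=o(\kappa^2m)$. We have $\norm{P_K\Phi}_4\lesssim m$. So the argument for Proposition \ref{static}(i), restricted to $K\gtrsim R\kappa$, gives
\[
\|\varphi*(\theta^2\Phi_>)\|_1\lesssim\sum_{K\gtrsim R\kappa}mD^3/K\lesssim\kappa^2m/R .
\]
Since $\norm{\Phi_\le}_4^2\lesssim m^2\log(CR/\eps)$, the sum $\theta^3+3\theta^2\Phi_\le$ differs from $(\theta+\Phi_\le)^3$ by $o(\kappa^2m)$ in the norm $\norm\cdot_1$. Lastly, by \eqref{transport},
\[
\norm{(\theta+\Phi_\le)^3-u_\le^3}_1\lesssim D^2\norm{\theta_>}_2\lesssim\kappa^2\,\frac{T\sqrt h}{R\kappa}\lesssim\frac{\kappa^2m}R\sqrt{h/\ell}.
\]
This proves \eqref{cubic}, and hence the claim.

\emph{Step 2: the field is near a critical point of the potential.} Take $S=1$. Choose $\chi$ with $\iint\chi=1$, vanishing near $s=0$ and $s=1$. Substituting $w=w_0+(w-w_0)$ in \eqref{approx}, we get
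\[
|w_0|\,|\eps^2w_0^2-1|\lesssim|\mathrm{Err}|+\Xi_1\big(1+\eps^2w_0^2+\eps^2\Xi_1^2\big).
\]
The right-hand side is bounded in probability. Hence, for every $\delta>0$ and every $R$, there is $b<\infty$ such that
\begin{equation}\label{step2}
\limsup\Q\big(|w_0|>b,\ \eps^2w_0^2<1-\eta\big)\le\delta .
\end{equation}

\emph{Step 3: near the barrier, the unstable modes are small.} Fix $\delta\in(0,\frac12)$. Let $R=\delta^{-2}$, and choose $b$ as in \eqref{step2}. Fix a real Schwartz function $\chi_0$ with $\norm{\chi_0}_{L^2}=1$ and frequencies of modulus at most $\frac12$. Let
\[
\omega=\sqrt{1+\Delta},\qquad \chi(s)=e^{-s\omega}\chi_0,\qquad a(s)=(w_s,\chi(s))+(w,\omega\chi(s)).
\]
Then $\chi_{ss}-\Delta\chi-\chi=0$. The symbol of $\omega$ is at least $\sqrt3/2$ on these frequencies, so every Schwartz seminorm of $\chi(s)$ is $O(e^{-s/2})$. In particular, the $L^1$ norm in \eqref{err} is bounded independently of $S$.

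On the event $\{|w_0|\le b\}$, identity \eqref{approx} gives
\[
|a(0)|\le|a(S)|+|\mathrm{Err}|+C\eps^2(b+\Xi_S)^3 .
\]
By \eqref{wbounds}, $\E|w(S,x)-w_0|\le C_R(S+|x|)$. Therefore
\[
\E\big[|a(S)|\1_{|w_0|\le b}\big]\le C_{R,b}\,Se^{-S/2}.
\]
We fix $S$ so that this is at most $\delta^2$. Markov's inequality and \eqref{err} now yield
\begin{equation}\label{step3}
\limsup\Q(|w_0|\le b)\le\limsup\Q(|a(0)|\le3\delta)+C\delta .
\end{equation}

\emph{Step 4: small unstable modes cost entropy.} Condition on $\tau$. Let $a_x$ be defined as $a(0)$, with $\chi_0(\cdot-x)$ in place of $\chi_0$. We let $x$ range over a square lattice in the rescaled torus, which has side $\kappa L$. Its spacing divides $\kappa L$ and is comparable to a large constant depending only on $\chi_0$. The number of lattice points is $\mathsf N\sim\kappa^2L^2$.

The variables $a_x$ involve only low modes. Under $\mu_\tau$, and conditionally on $u$, they are translates of the values of a standard white noise on the test functions $\chi_0(\cdot-x)$. Their covariance matrix is at least $\frac12I$, by the choice of the spacing. So $(a_x)$ is the sum of a vector of independent Gaussians of variance $\frac12$ and of an independent vector. It follows that
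\[
\int\exp\Big(\log\frac1\delta\sum_x\1_{|a_x|\le3\delta}\Big)\d\mu_\tau\le C^{\mathsf N}.
\]
The entropy inequality and the translation invariance of $\nu_\tau$ give
\[
\mathsf N\log(1/\delta)\,\nu_\tau(|a_0|\le3\delta)\le L^2Th(\tau)+C\mathsf N .
\]
We have $\mathsf N\sim L^2T\ell$ and $\bar h\le A\ell$. Averaging over $\tau$, we conclude that
\begin{equation}\label{step4}
\Q(|a(0)|\le3\delta)\le C/\log(1/\delta).
\end{equation}

\emph{Conclusion.} By \eqref{step2}, \eqref{step3} and \eqref{step4}, we can fix $\delta$, and with it $R$, so that $\Q(\eps^2w_0^2<1-\eta)\le\eta$ for large $t_*$. At time $\tau$, Proposition \ref{static}(ii) gives $\av{[u^2]}=\norm\theta_2^2+o(\kappa^2)$. Also $\norm\theta_2\ge\norm{\theta_\le}_2\ge\norm{u_\le}_2-o(\kappa)$. Hence
\[
\frac{\av{[u^2]}}{3\sigma}\ge\E[\eps^2w_0^2\,|\,\tau]-o(1),
\]
so that $\alpha(\tau)\le\eta+\Q(\eps^2w_0^2<1-\eta\,|\,\tau)+o(1)$. Averaging over $\tau$ proves the lemma.
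\end{proof}

\begin{proof}[Proof of Proposition \ref{relax}]
Let $d=f-e+C\beta$, with the constant from \eqref{a}. Then $d\ge h\ge0$, and $tf'\le-d+C'\beta$ by \eqref{c}. On every window, it follows that
\begin{equation}\label{drop}
f(2t_1)\le f(t_1)-\tfrac12\bar d+C\beta_1,\qquad f(2t_1)\le\bar f+C\beta_1 .
\end{equation}
Since $f\le d+e$, the second inequality and Lemma \ref{virial} give
\begin{equation}\label{level}
f(2t_1)\le C\big(\bar d+\ell^2\bar\alpha+\beta_1^{13/8}\big).
\end{equation}
We use the windows whose endpoints are of the form $2^{-k}t_*$, and we write $\ell_*=\ell(t_*)$.

First, we eliminate $\bar d$ from \eqref{level} by means of the first inequality in \eqref{drop}. We have $\ell^2\bar\alpha\lesssim\ell_*^2+\beta_1^{13/8}$. By Young's inequality, there is a constant $c>0$ such that
\[
f_+(2t_1)\le(1-c)f_+(t_1)+C\ell_*^2 .
\]
The number of windows between $t_*^{1/2}$ and $t_*^{3/4}$ is comparable to $\log t_*$. Initially $f\le\Lambda^C$, which is smaller than any power of $t_*$. Hence there is a constant $A_0$ such that $\beta\le A_0\ell$ on $[t_*^{3/4},t_*]$. In particular, $D^2\lesssim t_*\log t_*$ at time $t_*$.

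Next, fix $\eta\in(0,1)$ and a large constant $A\ge A_0$. Consider a window in $[t_*^{3/4},t_*]$. If $\bar d>A\inf_I\ell$, then $f(2t_1)\le f(t_1)-A\ell_*/4$ by \eqref{drop}. Otherwise Lemma \ref{instability} applies, and \eqref{level} gives $f(2t_1)\le C\eta\ell_*^2$ for large $t_*$. In both cases,
\[
f(2t_1)\le\max\big(f(t_1)-A\ell_*/4,\ C\eta\ell_*^2\big).
\]
There are at least $c\ell_*$ such windows, and $f\le A_0^2\ell_*^2$ at the start of the first one. If $cA/4>A_0^2$, we obtain $f(t_*)\le C\eta\ell_*^2$, with $C$ independent of $\eta$. Thus $f_+(t_*)=o(\ell_*^2)$. By \eqref{a} and \eqref{b}, at time $t_*$,
\[
h+\tfrac14T^{-2}\norm{\theta^2-3\sigma}_2^2=o(\ell_*^2).
\]
Since $\norm{\nabla\theta}_2^2\lesssim T^2h$ by \eqref{transport}, the proposition follows.
\end{proof}

\section{Removal of the localization and proof of the main theorems}\label{sec:end}

In this section $t=t_*$ and $\lambda=\sqrt{t\log t}$. The laws $\P$ and $\Q$ are translation invariant, and their total variation distance is $o(1)$. On $B(0,t_*)$, the periodic solution has the same law as the solution on the plane. It therefore suffices to prove each statement under $\Q$, around a uniformly distributed point $x_0\in\T$. By \eqref{sigma},
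\begin{equation}\label{constant}
\frac{3\sigma}{\lambda^2}\longrightarrow\frac9{8\pi}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a ball $B$, and let
\[
\tilde\Phi(x)=\lambda^{-1}\Phi(x_0+x/\lambda),\qquad \tilde\theta(x)=\lambda^{-1}\theta(x_0+x/\lambda).
\]
The covariance of $\mu_t$ gives
\[
\E\|\tilde\Phi\|_{H^{-\eps}(B)}^2\lesssim\lambda^{-2}T\log(\lambda/m)\lesssim\frac{\log\log t}{\log t}.
\]
By Proposition \ref{relax} and \eqref{constant}, both $\nabla\tilde\theta$ and $\tilde\theta^2-\frac9{8\pi}$ tend to $0$ in $L^2(B)$, in mean square. By Poincar\'e's inequality, $\tilde\theta$ is close in $L^2(B)$ to its average over $B$. The modulus of this average must then tend to $3/\sqrt{8\pi}$ in probability.

Hence the distance in $H^{-\eps}(B)$ from the rescaled solution to the pair of constants $\pm3/\sqrt{8\pi}$ tends to $0$ in probability. Under $\P$, the law of $u$ is invariant under $u\mapsto-u$. So each of the two constants has limiting probability $\frac12$.
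\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
(i) By \eqref{reorder} and \eqref{binomial},
\[
\wick{u^2}-2\sigma=(\theta^2-3\sigma)+2\Phi\theta+[\Phi^2].
\]
Propositions \ref{relax} and \ref{static}(i) give
\[
\norm{\varphi*(\wick{u^2}-2\sigma)}_1\le o(\lambda^2)+C_\varphi m^{3/4}D^{5/4}=o(\lambda^2).
\]
By \eqref{constant}, $2\sigma/\lambda^2\to\frac3{4\pi}$, and (i) follows.

(ii) Let $N=t^{C_1}$, with $C_1$ a large constant. On $\Omega_*$, Lemma \ref{good} gives $\norm{(1-\Pi_N)v}_{L^2(\T)}\le1$. Moreover,
\[
\norm{\Pi_Nv}_2\le\norm{\Pi_N\psi}_2+\norm{\Pi_N\Phi}_2+\norm\theta_2\lesssim\sqrt{t\log N}+D\lesssim\lambda .
\]
By translation invariance, $\E_\Q\norm v_{L^2(B)}^2\lesssim\lambda^2$. This proves the upper bound.

For the lower bound, take $\varphi\in C_c^\infty(B)$ with $\int\varphi=1$. We have
\[
\int\varphi\wick{u^2}-\int\varphi\wick{\psi^2}
=\int\varphi v^2+2\int\varphi v\,\Pi_N\psi+2\int\varphi v\,(1-\Pi_N)\psi .
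\]
If $C_1$ is large, the last term tends to $0$ in probability, by the $H^{9/10}$ bound in Lemma \ref{good}. In addition, $\lambda^{-1}\norm{\Pi_N\psi}_{L^2(B)}$ is bounded in probability. Put
\[
\mathsf v=\lambda^{-1}\norm v_{L^2(B)},\qquad \mathsf Z=\frac3{4\pi}-\lambda^{-2}\int\varphi\wick{\psi^2}.
\]
Using (i), we obtain
\[
|\mathsf Z|\le C\mathsf v^2+\mathsf K\mathsf v+\mathsf o,
\]
where $\mathsf K$ is bounded in probability and $\mathsf o$ tends to $0$ in probability.

Under $\P$, the variable $\mathsf Z$ is an $L^2$ limit of polynomials of degree two in Gaussian variables, and its mean is $\frac3{4\pi}$. The Carbery--Wright inequality \cite{CW} states that such a variable satisfies $\P(|\mathsf Z|\le\delta\norm{\mathsf Z}_{L^2})\le C\delta^{1/2}$. Consequently $\lim_{\delta\to0}\limsup_{t\to\infty}\P(\mathsf v\le\delta)=0$, which is the lower bound.
\end{proof}

\end{document}
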